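\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\minus}{\smallsetminus}
\newcommand{\V}{\mathcal{V}}

\begin{document}

\title{From separating manifolds to trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the splitting theorems of Stallings and Papasoglu to all dimensions. If a group of type $FP_{n+1}$ is $(n-1)$--acyclic at infinity and is coarsely separated by a coarse Poincar\'e duality space of dimension $n$, then it either splits or is a coarse Poincar\'e duality group of dimension $n+1$. As a consequence, a large class of splittings over Poincar\'e duality groups is preserved by quasi-isometries. A parallel argument applies to groups acting on highly connected compact spaces, such as boundaries of hyperbolic groups, and produces an action on a tree from a single cut set which is a manifold.
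\end{abstract}

\maketitle

\section{Introduction}

Our aim is to produce an action on a tree from one separating hypersurface, assuming nothing about how it meets its translates. Haulmark and Manning \cite{HM26} build an action on a cube complex from an invariant, point-convergent family of cut sets, and they obtain a tree when the cut sets do not separate one another. We show that if one cut set is a manifold and the ambient space is sufficiently connected, then the discreteness and nesting needed for a tree come for free. The translates of the cut set may well cross and accumulate. The family which behaves well consists of larger sets, indexed by cohomology classes.

The argument does not need a boundary, and we state it first for Cayley graphs. Throughout, $k=\mathbb{Z}/2$, and all (co)homology and finiteness conditions are taken over $k$. A group \emph{splits} if it is a nontrivial amalgam or an HNN extension.

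\begin{definition}\label{def:cut}
Let $G$ be a group with a fixed finite generating set, and let $W\subset G$. A subset of $G$ is \emph{shallow} if it lies in some metric neighborhood $N_r(W)$, and \emph{deep} otherwise. For $A\subset G$ put $A^*=G\minus A$, and let $\Fr A$ be the set of endpoints of edges joining $A$ to $A^*$. We call $A$ a \emph{cut along $W$} if $\Fr A$ is shallow. The cut is \emph{proper} if $A$ and $A^*$ are both deep. If there is a proper cut along $W$, then $W$ \emph{coarsely separates} $G$.
\end{definition}

Our hypersurfaces are the \emph{coarse $PD_n$ spaces} of Kapovich and Kleiner \cite{KK05}; see Definition~\ref{def:pd}. Examples are coarsely embedded copies of $\mathbb{R}^n$, of $\mathbb{H}^n$, or of the universal cover of any closed aspherical $n$--manifold. We ask the following of the ambient group.

\begin{assumption}\label{as:main}
Let $n\ge1$, and let $G$ be a group of type $FP_{n+1}$ with $H^i(G;kG)=0$ for all $i\le n$.
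\end{assumption}

The vanishing condition says that $G$ is $(n-1)$--acyclic at infinity. For $n=1$ the assumption holds for all finitely presented one-ended groups, and for $n=2$ it holds for all groups of type $F_3$ which are simply connected at infinity. It holds for every virtual duality group of dimension greater than $n$, and it is a quasi-isometry invariant (see \cite{Mar18,Mar24}).

\begin{thmA}\label{thm:main}
Under Assumption~\ref{as:main}, suppose that a coarse $PD_n$ space $W\subset G$ coarsely separates $G$. Then $G$ splits or is a coarse $PD_{n+1}$ group. More precisely, one of the following holds.
\begin{enumerate}
\item\label{A:three} $G$ splits over a subgroup at finite Hausdorff distance from $W$.
\item\label{A:two} $G$ acts on a tree without inversions and with unbounded orbits. The set $W$ lies in a neighborhood of a vertex stabilizer $H$, and every edge stabilizer is conjugate into $H$. Each subgroup of $H$ of finite cohomological dimension has cohomological dimension at most $n$.
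\item\label{A:pd} $G$ is a coarse $PD_{n+1}$ group.
\end{enumerate}
\end{thmA}

The corresponding statement for $n=0$ is Stallings' theorem \cite{Sta71}. For $n=1$, Papasoglu \cite{Pap05} proved that a finitely presented one-ended group which is coarsely separated by a line splits over a two-ended subgroup or is virtually a surface group.

\begin{remark}
Triangle groups show that alternative~\eqref{A:pd} is needed. The lamplighter group shows that finite generation is not enough to get a splitting over a two-ended group \cite{Pap12}. The condition on $W$ cannot be weakened to a bound on dimension, since there are one-ended hyperbolic groups which are coarsely separated by a tree and do not split \cite{DP10}.

In one respect Theorem~\ref{thm:main} says less than Papasoglu's theorem: we do not prove that the edge groups in~\eqref{A:two} are coarse $PD_n$ groups. In particular, when $W$ is a quasiflat we obtain a splitting, but not the virtually abelian edge group asked for in \cite[Question 1.7]{BGT26}.
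\end{remark}

A finitely generated edge group coarsely separates \cite[Lemma 2.2]{Pap12}. Thus if $G$ satisfies Assumption~\ref{as:main}, splits over a coarse $PD_n$ group, and is not coarse $PD_{n+1}$, then every group quasi-isometric to $G$ splits. When the vertex groups are also acyclic at infinity, we can identify the new edge group.

\begin{thmA}\label{thm:qi}
Let $G$ be the fundamental group of a finite graph of groups whose vertex groups satisfy Assumption~\ref{as:main} and whose edge groups are coarse $PD_n$ groups. Let $f\colon G\to G'$ be a quasi-isometry to a finitely generated group. Then for each edge group $C$, the group $G'$ splits over a subgroup at finite Hausdorff distance from $f(C)$.
\end{thmA}

For example, this applies to all amalgams over $\mathbb{Z}^2$ or over a closed surface group, when the factors are virtual duality groups of dimension at least three.

In Section~\ref{sec:compact} we return to the setting of \cite{HM26}, where a group acts on a space by homeomorphisms. The counterpart of Assumption~\ref{as:main} is stated in terms of reduced \v{C}ech cohomology.

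\begin{assumption}\label{as:top}
Let $d\ge1$, and let $M$ be a compact metric space such that the following hold for all $i\le d$ and $x\in M$.
\begin{enumerate}
\item\label{T:global} $\tilde H^i(M)=0$.
\item\label{T:local} Each closed neighborhood $L$ of $x$ contains a closed neighborhood $K$ of $x$ for which $\tilde H^i(L)\to\tilde H^i(K)$ is zero.
\item\label{T:punct} Each open neighborhood $U'$ of $x$ contains an open neighborhood $U$ of $x$ for which $\tilde H^i(M\minus U)\to\tilde H^i(M\minus U')$ is zero.
\end{enumerate}
\end{assumption}

In degree zero these conditions say that $M$ is connected, locally connected, and without cut points. Recall that a family of subsets of $M$ is point-convergent, or \emph{null}, if for each $\eta>0$ only finitely many members have diameter at least $\eta$.

\begin{thmA}\label{thm:top}
Under Assumption~\ref{as:top}, suppose that $M$ is separated by a subset $C$ homeomorphic to a closed, connected, triangulable $d$--manifold. Let $G$ be any group acting on $M$ by homeomorphisms, with all orbits dense. Then one of the following holds.
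\begin{enumerate}
\item Some nonzero class in $H^{d+1}(M)$ has finite $G$--orbit.
\item $G$ acts on a tree without inversions and with unbounded orbits. There is a closed set $Z\supset C$ whose translates form a null family, and a vertex stabilizer $H$ of finite index in $\Stab(Z)$. Every edge stabilizer is conjugate into $H$.
\end{enumerate}
\end{thmA}

The embedding of $C$ may be wild. For hyperbolic groups we get a higher-dimensional version of Bowditch's theorem that a cut pair in the boundary forces a splitting, unless the boundary is a circle \cite{Bow98}.

\begin{corA}\label{cor:hyp}
Let $G$ be a hyperbolic group whose boundary satisfies conditions \eqref{T:global} and \eqref{T:local} of Assumption~\ref{as:top}, as it does if it is $d$--connected and locally $d$--connected. Suppose that $\partial G$ is separated by a closed, connected, triangulable $d$--manifold $C$. Then either $G$ is a coarse $PD_{d+2}$ group, or $G$ is a nontrivial graph of groups with a quasiconvex vertex group whose limit set contains $C$.
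\end{corA}

\subsection{Relation to the work of Margolis}

Quasi-isometry invariance of splittings with Poincar\'e duality \emph{vertex} groups was studied by Mosher--Sageev--Whyte \cite{MSW03} and Papasoglu \cite{Pap07}. The work closest to ours is that of Margolis \cite{Mar18}. He obtains a splitting when a coarse $PD_n$ space has \emph{three} complementary components, each satisfying a homological condition called \emph{essentiality}. With two essential components he obtains a codimension one subgroup, but not a splitting. Under Assumption~\ref{as:main} we remove both restrictions. Proposition~\ref{prop:nonzero} shows that essentiality is automatic, and Section~\ref{sec:two} constructs a tree from two components. Theorem~\ref{thm:qi} is proved in \cite{Mar18} for an edge group which has three deep complementary components and no separating subgroup of infinite index.

We use two results of Margolis. The first is his quasi-isometry invariance theorem for groups acyclic at infinity, applied to the identity map.

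\begin{theorem}[{\cite[Section 1]{Mar18}}]\label{thm:M1}
Under Assumption~\ref{as:main}, let $K\le G$ be a coarse $PD_n$ group. Suppose that there are three disjoint deep cuts along $K$, and that no subgroup of infinite index in $K$ coarsely separates $G$. Then $G$ splits over a subgroup at finite Hausdorff distance from $K$.
\end{theorem}

The second extends a theorem of Farrell \cite{Far75}.

\begin{theorem}[{\cite[Theorem A]{Mar24}}]\label{thm:M2}
Under Assumption~\ref{as:main}, if $H^{n+1}(G;kG)$ has a nonzero finite-dimensional invariant subspace, then $G$ is a coarse $PD_{n+1}$ group.
\end{theorem}

The idea of studying a hypersurface through the stabilizer of its Mayer--Vietoris class also comes from \cite{Mar18}, which builds on the unpublished theory of mobility sets due to Kleiner. Lemmas~\ref{lem:basic} and~\ref{lem:mobile} and the start of the proof of Proposition~\ref{prop:three} are versions of arguments found there.

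\section{Preliminaries}

\subsection{The tree dual to a system of partitions}

Let $\V$ be a transitive $G$--set. A \emph{system of partitions} on $\V$ is a $G$--invariant choice of an equivalence relation $\sim_a$ on $\V\minus\{a\}$ for each $a\in\V$. We say that $a$ \emph{separates} $b$ from $c$ if $b,c\neq a$ and $b\not\sim_a c$. The next lemma is Bowditch's passage from a discrete pretree to a simplicial tree \cite{Bow98}. We include a proof.

\begin{lemma}\label{lem:tree}
Suppose that a system of partitions satisfies the following.
\begin{enumerate}
\item[(S1)] If $a$ separates $b$ from $c$, then $b$ does not separate $a$ from $c$.
\item[(S2)] Any two elements are separated by only finitely many others.
\item[(S3)] Each relation $\sim_a$ has at least two classes.
\end{enumerate}
Then $G$ acts with unbounded orbits on a tree in which $\V$ is an orbit of vertices and every edge has exactly one endpoint in $\V$.
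\end{lemma}

\begin{proof}
A \emph{flag} is a pair $(a,P)$ with $P$ a class of $\sim_a$. Write $(a,P)\approx(b,Q)$ if the flags are equal, or if $b\in P$, $a\in Q$, and nothing separates $a$ from $b$. To check transitivity, suppose $(a,P)\approx(b,Q)\approx(c,S)$ with $b\ne a,c$. If $a=c$ then $P=S$, as both contain $b$. Otherwise $c\in P$, because $a$ does not separate $b$ from $c$, and likewise $a\in S$. The element $b$ does not separate $a$ from $c$, since both lie in $Q$. Any other element separating $a$ from $c$ would separate $b$ from one of them. So $(a,P)\approx(c,S)$.

Let $T$ be the bipartite graph whose vertices are the elements of $\V$ and the $\approx$--classes, and in which each flag $(a,P)$ is an edge from $a$ to its class.

If nothing separates $b$ from $c\neq b$, they are at distance two in $T$. Suppose $a$ separates $b$ from $c$. If $e$ separates $a$ from $b$, then $e\sim_a b$ by (S1). Thus $a$ separates $e$ from $c$, so $a\sim_e c$ by (S1), and $e$ separates $b$ from $c$. Hence the pair $a,b$ has fewer separators than the pair $b,c$, and by symmetry so does the pair $a,c$. By (S2) and induction, $T$ is connected.

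Let $a_0,\dots,a_m$, with $m\geq 1$, be the successive elements of $\V$ on a path without backtracking. Each $a_i$ with $0<i<m$ separates $a_{i-1}$ from $a_{i+1}$. We claim that
\begin{equation}\label{eq:path}
a_0\neq a_m\quad\text{and}\quad a_0\sim_{a_m}a_{m-1}.
\end{equation}
This is clear for $m=1$. If it holds for $m-1$, then $a_{m-1}$ separates $a_m$ from $a_0$, and (S1) gives it for $m$. So $T$ is a tree.

If $(a,P)$ is a flag and $b\in P$, then by \eqref{eq:path} the geodesic from $b$ to $a$ ends with the edge $(a,P)$. Together with (S3), this shows that every vertex has valence at least two. Hence $T$ is unbounded, and so is the orbit $\V$.
\end{proof}

If $G$ is finitely generated, Bass--Serre theory then gives a splitting of $G$ over an edge stabilizer.

\subsection{Controlled complexes}\label{sec:controlled}

A \emph{complex over} $X\subset G$ is an augmented chain complex $P_*\xrightarrow{\varepsilon}k$ of based vector spaces, in which each basis element, or \emph{cell}, has a position in $X$. We require that every point carries a $0$--cell, that $\varepsilon$ is $1$ on $0$--cells, that in each degree the number of cells at a point is bounded, and that the boundary maps are controlled. Here a linear map is \emph{controlled} if it sends each cell to a chain supported a bounded distance away, the bound depending only on the degree. The complex is \emph{uniformly acyclic} if in each degree, every reduced cycle supported in $N_r(x)$ bounds in $N_{r'}(x)$, with $r'$ independent of $x$.

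We write $P^*_c$ for the finitely supported cochains. We regard cochains as functionals, so that $\delta u=u\partial$. Composition with a controlled map preserves finite support, and controlled maps extend to infinite sums of cells.

\begin{definition}[\cite{KK05,Mar18}]\label{def:pd}
The set $W\subset G$ is a \emph{coarse $PD_n$ space} if there is a uniformly acyclic complex $P_*$ over $W$, with controlled chain maps $D\colon P_*\to P_c^{n-*}$ and $\bar D\colon P_c^{n-*}\to P_*$ which are inverse up to controlled homotopies. This property is invariant under coarse equivalence. A group having it is a \emph{coarse $PD_n$ group}.
\end{definition}

We need two consequences. First, $H^n_c(P)\cong H_0(P)=k$, and the generator is represented by $D\sigma$ for any $0$--cell $\sigma$. Second, the infinite $n$--cycle $[W]=\bar D\varepsilon$ satisfies
\begin{equation}\label{eq:fund}
D[W]=\varepsilon,
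\end{equation}
because $\varepsilon$ is a cocycle of degree zero and so the homotopy contributes nothing.

Now let $G$ satisfy Assumption~\ref{as:main}. Extend the chain complex of the Cayley graph to a free resolution $F_*$ of $k$ which is finitely generated in degrees at most $n+1$. In these degrees, which are the only ones we use, $F_*$ is a complex over $G$. The space
\[V=H^{n+1}(G;kG)\]
consists of the cochains in $F^{n+1}_c$ which vanish on finite cycles, modulo $\delta F^n_c$. The group $G$ acts on it by translation. Finitely supported cocycles of degree at most $n$ lie in $\delta F^*_c$, by assumption. Up to translation a ball of radius $r$ supports only finitely many chains and cochains. So for each $r$ there is $r'$ with the following properties.
\begin{enumerate}
\item[(F1)] A reduced cycle of degree at most $n$ in $N_r(x)$ bounds in $N_{r'}(x)$.
\item[(F2)] An element of $\delta F^i_c$, $i\le n$, which is supported in $N_r(x)$ is the coboundary of a cochain supported in $N_{r'}(x)$.
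\end{enumerate}

We end with two elementary observations.

\begin{lemma}\label{lem:elem}
\begin{enumerate}
\item\label{E:side} If $A$ is a cut along $W$ and $Y\cap A$ is shallow, then $N_t(Y)\cap A$ is shallow for every $t$.
\item\label{E:balls} If $H\le G$ has infinite index, then no neighborhood $N_t(H)$ contains arbitrarily large balls.
\end{enumerate}
\end{lemma}

\begin{proof}
A path from $A$ to $Y$ either ends in $Y\cap A$ or meets $\Fr A$, which gives (1). For (2), translate the balls by $H$ so that their centers lie in $N_t(1)$. It would follow that $G=N_t(H)$.
\end{proof}

\section{Classes from cuts}\label{sec:classes}

In this section and the next, $G$ satisfies Assumption~\ref{as:main} and $W\subset G$ is a coarse $PD_n$ space with complex $P_*$. We attach a class in $V$ to each cut along $W$, and show that it detects whether the cut is proper.

Filling cycles one degree at a time, using (F1) and the uniform acyclicity of $P_*$, we choose augmentation-preserving chain maps and a homotopy
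\[\iota\colon P_*\to F_*,\qquad \rho\colon F_*\to P_*,\qquad 1+\iota\rho=\partial h+h\partial.\]
The maps $\iota$ and $\rho$ are defined in degrees at most $n+1$, and $h$ in degrees at most $n$. The map $\iota$ is controlled. For each $R$, the maps $\rho$ and $h$ are controlled on the cells in $N_R(W)$.

Let $A$ be a cut along $W$. Let $\pi_A$ be the projection of $F_*$ onto the span of the cells positioned in $A$, and set
\[\kappa_A=\partial\pi_A+\pi_A\partial .\]
This is a controlled map of degree $-1$ which commutes with $\partial$ and kills all cells far from $\Fr A$. In particular $\rho\kappa_A$ and $h\kappa_A$ are controlled.

\begin{definition}
Let $c\in P^n_c$ represent the generator of $H^n_c(P)$. The \emph{class of the cut} $A$ is
\[\alpha(A)=[c\rho\kappa_A]\in V.\]
\end{definition}

The cochain $c\rho\kappa_A$ vanishes on finite cycles because $H_n(P)=0$. Its class does not depend on $c$, since $(\delta e)\rho\kappa_A=\delta(e\rho\kappa_A)$. The class is additive under symmetric difference of cuts, and $\alpha(G)=0$. So $\alpha(A^*)=\alpha(A)$.

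\begin{lemma}\label{lem:basic}
For each cut $A$ along $W$ there is an $r$ such that $\Fr A\subset N_r(W)$ and the following hold.
\begin{enumerate}
\item\label{B:local} For every $w\in W$, the class $\alpha(A)$ has a representative supported in $N_r(w)\cap N_r(\Fr A)$. In particular, if $\alpha(A)\ne0$ then $W\subset N_{2r}(\Fr A)$.
\item\label{B:deep} For every $R$, the class $\alpha(A)$ has a representative supported in $A\minus N_R(W)$, and another in $A^*\minus N_R(W)$.
\item\label{B:both} If $\beta\in V$ has a representative supported in $A\minus N_r(W)$ and another in $A^*\minus N_r(W)$, then $\beta\in\{0,\alpha(A)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For \eqref{B:local}, take $c=D\sigma$ with $\sigma$ a $0$--cell at $w$.

For \eqref{B:deep}, let $\tilde c\in F^n_c$ equal $c\rho$ on the cells in $N_{R'}(W)$ and vanish elsewhere. If $R'$ is large, then $\delta\tilde c$ vanishes on $N_R(W)$ and
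\begin{equation}\label{eq:deep}
c\rho\kappa_A=\tilde c\kappa_A=(\delta\tilde c)\pi_A+\delta(\tilde c\pi_A).
\end{equation}
So $(\delta\tilde c)\pi_A$ and $(\delta\tilde c)\pi_{A^*}$ are the required representatives.

For \eqref{B:both}, call the two representatives $b^+$ and $b^-$, and write $b^++b^-=\delta u$ with $u\in F^n_c$. Then $u\kappa_A=b^++\delta(u\pi_A)$ represents $\beta$. The homotopy formula gives
\[u\kappa_A=(u\iota)\rho\kappa_A+(\delta u)h\kappa_A+\delta(uh\kappa_A).\]
Choose $r$ so that the images of $\iota$ and $h\kappa_A$ are supported in $N_r(W)$. Then the middle term vanishes and $u\iota$ is a finitely supported cocycle. Hence $\beta$ is $0$ or $\alpha(A)$, according to the class of $u\iota$ in $H^n_c(P)$.
\end{proof}

The next proposition is where acyclicity at infinity enters. We spread a null-homology of $\alpha(A)$ over all of $W$, and then sum over the fundamental cycle.

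\begin{proposition}\label{prop:nonzero}
A cut $A$ along $W$ is proper if and only if $\alpha(A)\neq0$.
\end{proposition}

\begin{proof}
If $A$ or $A^*$ is shallow, then $\alpha(A)=0$ by Lemma~\ref{lem:basic}\eqref{B:deep}.

Suppose that $\alpha(A)=0$. For $0\le j\le n$ define
\[\Theta\colon P_j\to F_c^{n+1-j},\qquad \Theta(\sigma)=(D\sigma)\rho\kappa_A.\]
These maps are controlled, and $\delta\Theta(\sigma)=\Theta(\partial\sigma)$ when $j\ge1$. We construct controlled maps $s\colon P_j\to F_c^{n-j}$ such that
\begin{equation}\label{eq:null}
\delta s(\sigma)=\Theta(\sigma)+s(\partial\sigma).
\end{equation}
If $\sigma$ is a $0$--cell, the right side is $\Theta(\sigma)$. This represents $\alpha(A)=0$, so it lies in $\delta F^n_c$. If $\sigma$ is a $j$--cell with $1\le j\le n$, then by induction the right side is a finitely supported cocycle of degree $n+1-j\le n$. It lies in $\delta F_c^{n-j}$ by Assumption~\ref{as:main}. In both cases it is supported a bounded distance from $\sigma$, so (F2) provides $s(\sigma)$ with the required control.

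Now sum \eqref{eq:null} over the cells of $[W]$. The sums are locally finite and $\partial[W]=0$, so \eqref{eq:fund} gives
\[\delta(s[W])=\Theta[W]=\varepsilon\rho\kappa_A=\varepsilon\kappa_A=\delta\mathbf{1}_A.\]
The Cayley graph is connected, so the function $\mathbf{1}_A+s[W]$ is constant. The support of $s[W]$ is shallow, and therefore $A$ or $A^*$ is shallow.
\end{proof}

\begin{lemma}\label{lem:mobile}
If $A_1,\dots,A_m$ are cuts along $W$, then $W$ lies in a neighborhood of the subgroup $K=\bigcap_i\Stab(\alpha(A_i))$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}\eqref{B:local}, the classes $w^{-1}\alpha(A_i)$ with $w\in W$ have representatives in a fixed ball. So the tuple $(w^{-1}\alpha(A_i))_i$ takes finitely many values. If $w$ and $w'$ give the same value, then $w'\in Kw$. Thus $W$ lies in finitely many right cosets of $K$.
\end{proof}

\section{Trees from classes}\label{sec:trees}

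In this section we prove Theorem~\ref{thm:main}, so we assume that $W$ coarsely separates $G$. The cuts along $W$, modulo shallow sets, form a Boolean algebra. Either $G$ is a disjoint union of three deep cuts, or there is just one proper cut up to complements and shallow sets.

\subsection{Three sides}

\begin{proposition}\label{prop:three}
If $G$ is a disjoint union of three deep cuts $A_1,A_2,A_3$ along $W$, then $G$ splits over a subgroup at finite Hausdorff distance from $W$.
\end{proposition}

\begin{proof}
The classes $\alpha_i=\alpha(A_i)$ are nonzero by Proposition~\ref{prop:nonzero}. Their sum is zero, so they are distinct. Let $K$ be the intersection of their stabilizers. By Lemma~\ref{lem:mobile}, $W$ lies in a neighborhood of $K$.

Each $\alpha_i$ has a representative within a uniform distance of each $x\in K$. Suppose that $x$ is very far from $W$, say in $A_1$. Then $\alpha_2$ has a representative in $A_1$ far from $W$. By Lemma~\ref{lem:basic}\eqref{B:deep} it has another in $A_2\subset A_1^*$ far from $W$. Lemma~\ref{lem:basic}\eqref{B:both} gives $\alpha_2=\alpha_1$, a contradiction. So $K$ is at finite Hausdorff distance from $W$. It is therefore a coarse $PD_n$ group, and it has infinite index in $G$.

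Suppose that $K'\le K$ and that $B$ is a proper cut along $K'$. Both $B$ and $B^*$ contain arbitrarily large balls, so $B$ is a proper cut along $W$ by Lemma~\ref{lem:elem}\eqref{E:balls}. By Proposition~\ref{prop:nonzero} and Lemma~\ref{lem:basic}\eqref{B:local}, $W$ lies in a neighborhood of $\Fr B$. Hence $K$ lies in a neighborhood of $K'$, and $K'$ has finite index in $K$. Theorem~\ref{thm:M1} now applies.
\end{proof}

\subsection{Two sides}\label{sec:two}

For this subsection, suppose that $A$ is the only proper cut along $W$, up to complements and shallow sets. Put $\alpha=\alpha(A)\ne0$ and $H=\Stab(\alpha)$, and suppose that $H$ has infinite index in $G$. By Lemma~\ref{lem:mobile}, $W$ lies in a neighborhood of $H$.

Let $\V\subset V$ be the orbit of $\alpha$. For $a\in\V$ let $Z_a=\{g\mid g\alpha=a\}$, a left coset of $H$. If $g\in Z_a$ we call $gW$ a \emph{wall of type $a$}, with \emph{sides} $gA$ and $gA^*$. The walls of type $a$ lie in a uniform neighborhood of $Z_a$. Walls of the same type may cross. We will see that walls of different types cannot.

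\begin{lemma}\label{lem:apart}
If $gW$ lies in a neighborhood of $W$, then $g\alpha=\alpha$.
\end{lemma}

\begin{proof}
The set $gA$ is a cut along $W$. It and its complement contain arbitrarily large balls, so it is proper by Lemma~\ref{lem:elem}\eqref{E:balls}. Thus it agrees with $A$ or $A^*$ up to a shallow set. By Proposition~\ref{prop:nonzero} and Lemma~\ref{lem:basic}\eqref{B:local}, $W$ lies in a neighborhood of $\Fr(gA)$, and hence of $gW$. Translating Lemma~\ref{lem:basic}\eqref{B:deep} by $g$, we find representatives of $g\alpha$ in $A$ and in $A^*$ which are arbitrarily far from $W$. So $g\alpha=\alpha$ by Lemma~\ref{lem:basic}\eqref{B:both}.
\end{proof}

\begin{lemma}\label{lem:side}
There is an $R$ such that for every $b\in\V\minus\{\alpha\}$, the set $Z_b\minus N_R(W)$ is deep and is contained in $A$ or in $A^*$.
\end{lemma}

\begin{proof}
The set $Z_b$ is deep by Lemma~\ref{lem:apart}, since one of its neighborhoods contains a wall of type $b$. Let $r$ be as in Lemma~\ref{lem:basic}, let $\alpha$ have a representative in $N_t(1)$, and put $R=r+t$. For $x\in Z_b\minus N_R(W)$, the ball $N_t(x)$ supports a representative of $b$. It misses $N_r(W)$, so it lies on the same side as $x$. By Lemma~\ref{lem:basic}\eqref{B:both}, such points $x$ cannot occur on both sides.
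\end{proof}

We say that $b$ \emph{lies on} the side containing $Z_b\minus N_R(W)$. By translation, every $b\neq a$ lies on exactly one side of each wall of type $a$. Declare $b\sim_a c$ if $b$ and $c$ lie on the same side of every wall of type $a$.

\begin{proposition}\label{prop:system}
This system of partitions satisfies the hypotheses of Lemma~\ref{lem:tree}.
\end{proposition}

\begin{proof}
(S1). Suppose that $a$ separates $b$ from $c$, and $b$ separates $a$ from $c$. After translating and renaming sides, we may assume that $a=\alpha$, that $c$ lies on $A$, and that $b$ lies on $A^*$. There is also a wall $W'$ of type $b$ with sides $B$ and $B^*$, such that $c$ lies on $B$ and $a$ lies on $B^*$. Since $Z_b\cap A$ is shallow, Lemma~\ref{lem:elem}\eqref{E:side} shows that
\begin{equation}\label{eq:far}
N_t(W')\cap A\text{ lies in a neighborhood of $W$, for every $t$.}
\end{equation}
We have
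\[\Fr(A\cap B)\subset\big(\Fr A\cap N_1(B)\big)\cup\big(\Fr B\cap N_1(A)\big).\]
So $\Fr(A\cap B)$ lies in a neighborhood of $W$ by \eqref{eq:far}, and in a neighborhood of $W'$ by symmetry. If $A\cap B$ were a proper cut along $W$, then Proposition~\ref{prop:nonzero} and Lemma~\ref{lem:basic}\eqref{B:local} would put $W$ in a neighborhood of $W'$. This is ruled out by Lemma~\ref{lem:apart}, since $a\ne b$. The complement of $A\cap B$ contains $A^*$, so $A\cap B$ is shallow.

On the other hand, $Z_c\cap A$ has points arbitrarily far from $W$. By \eqref{eq:far}, those which are far enough from $W$ are outside $N_R(W')$, and so belong to $B$. Thus $A\cap B$ is deep, a contradiction.

(S2). Fix a path $\gamma$ from a point of $Z_b$ to a point of $Z_c$. Suppose $b$ and $c$ lie on opposite sides of a wall $gW$. Then either an endpoint of $\gamma$ is in $N_R(gW)$, or $\gamma$ meets $\Fr(gA)$. In both cases the coset $gH$ meets a fixed neighborhood of $\gamma$. This leaves finitely many possibilities for $g\alpha$.

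(S3). By Lemma~\ref{lem:elem}\eqref{E:balls}, each of $A$ and $A^*$ contains a point $x$ outside $H\cup N_R(W)$. The class $x\alpha$ differs from $\alpha$ and lies on the side containing $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If there are three disjoint deep cuts, Proposition~\ref{prop:three} gives~\eqref{A:three}. Otherwise let $H$ be the stabilizer of the class of the proper cut. This class is nonzero by Proposition~\ref{prop:nonzero}. If $H$ has finite index, Theorem~\ref{thm:M2} gives~\eqref{A:pd}. If $H$ has infinite index, Proposition~\ref{prop:system} and Lemma~\ref{lem:tree} give the tree in~\eqref{A:two}, and $W$ lies near $H$ by Lemma~\ref{lem:mobile}. The statement about dimension is Proposition~\ref{prop:dim} below.
\end{proof}

\section{Vertex stabilizers}\label{sec:stab}

We now study the stabilizer of a class. We bound its dimension in general, and then give a condition under which it is no larger than $W$.

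\subsection{Dimension}

The use of non-equivariant chain maps in the next proof is in the spirit of \cite{Mar24}.

\begin{proposition}\label{prop:dim}
Under Assumption~\ref{as:main}, let $E\le G$ have infinite index and fix a nonzero class $\alpha\in V$. Then $H^p(E;\Lambda)=0$ for all $p>n$ and all free $kE$--modules $\Lambda$. In particular, if the cohomological dimension of $E$ is finite, it is at most $n$.
\end{proposition}

\begin{proof}
Let $N=F^{n+1}_c/\delta F^n_c$, which contains $V$. By Assumption~\ref{as:main}, the complex
\[L_*:\qquad F^1_c/\delta F^0_c\to F^2_c\to\dots\to F_c^{n+1}\]
is a resolution of $N$ of length $n$. We claim that it consists of free $kE$--modules. Only the first term needs an argument.

The quotient of the Cayley graph by $E$ is infinite, connected and locally finite. Choose a maximal family of disjoint rays in it. The remaining vertices span a graph with finite components. Add a spanning tree of each component, and one edge joining it to a ray. The result is a spanning forest of one-ended trees, which lifts to an $E$--invariant forest of the same kind in the Cayley graph. Each edge of this forest cuts off a finite set from its tree, and the coboundary of that set contains no other edge of the forest. So restriction maps $\delta F^0_c$ onto the finitely supported cochains on the forest. It is injective because the trees are infinite. Hence the edges outside the forest form a basis of $F^1_c/\delta F^0_c$, and $E$ permutes them freely. This proves the claim.

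Call a $k$--linear map $\lambda$ of $kE$--modules \emph{almost equivariant} if $\{e^{-1}\lambda(ex)\mid e\in E\}$ is finite for each $x$. Such maps are closed under sums and composition. An almost equivariant map $\lambda$ from a free module lifts through any surjection of modules. Indeed, if $\phi$ is a set-theoretic section of the surjection, we may send $ex$ to $e\phi(e^{-1}\lambda(ex))$ for each $x$ in a $kE$--basis. The usual comparison theorem for resolutions therefore holds for almost equivariant maps and homotopies.

Choose a linear map $z\colon N\to k$ with $z(\alpha)=1$. It is almost equivariant because $k$ is finite. Let $Q_*$ be a free resolution of $k$ over $kE$. The maps $k\cong k\alpha\subset N\xrightarrow{z}k$ lift to almost equivariant chain maps $Q_*\to L_*\to Q_*$. The composite vanishes in degrees above $n$, and is almost equivariantly homotopic to the identity.

Write $\Lambda=kE\otimes B$ for a vector space $B$. Then $\operatorname{Hom}_E(Q_p,\Lambda)$ is the space of linear maps $\psi\colon Q_p\to B$ such that, for each $x$, we have $\psi(ex)=0$ for all but finitely many $e$. This condition is preserved by precomposition with almost equivariant maps. Hence the identity of $H^p(E;\Lambda)$ is zero for $p>n$. The last assertion follows because a finite cohomological dimension is detected by free coefficients \cite[VIII.2.3]{Bro82}.
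\end{proof}

\subsection{Acyclic vertex groups}

We keep the notation of Section~\ref{sec:classes}.

\begin{proposition}\label{prop:trapped}
Let $A$ be a proper cut along $W$. Suppose that $Y^+,Y^-\subset G$ satisfy the following.
\begin{enumerate}
\item Each $Y^\pm$ is coarsely equivalent to a group satisfying Assumption~\ref{as:main}.
\item $W$ lies in a neighborhood of each $Y^\pm$.
\item $Y^+\cap A^*$ and $Y^-\cap A$ are shallow.
\end{enumerate}
Then $\Stab(\alpha(A))$ is at finite Hausdorff distance from $W$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:mobile} it suffices to show that the stabilizer is shallow. Transport resolutions of the two groups to complexes $F^\pm_*$ with cells positioned in $Y^\pm$. They satisfy (F1) and (F2), and $H^n_c(F^\pm)=0$. Choose controlled augmentation-preserving chain maps
\[P_*\xrightarrow{\ j_\pm\ }F^\pm_*\xrightarrow{\ \iota_\pm\ }F_*.\]
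The composites are homotopic to $\iota$ by controlled homotopies. So there is an $R$ such that whenever $u\in F^n_c$ and $\delta u$ vanishes on $N_R(W)$, the cochains $u\iota$ and $u\iota_\pm j_\pm$ are cohomologous cocycles. Write $\deg u\in k$ for their class in $H^n_c(P)$.

Take $\tilde c$ as in \eqref{eq:deep}, and put $b^+=(\delta\tilde c)\pi_A$ and $b^-=(\delta\tilde c)\pi_{A^*}$. We truncate so far from $W$ that $b^\pm$ vanish on $N_R(W)$ and $\tilde c\iota=c\rho\iota$. By Lemma~\ref{lem:elem}\eqref{E:side} we may also arrange that $b^+\iota_-=0$ and $b^-\iota_+=0$. Since $\rho\iota$ is homotopic to the identity by a controlled homotopy, $\deg\tilde c=1$.

Let $x$ fix $\alpha(A)$, and write $b^++xb^+=\delta u$ with $u\in F^n_c$. Put $u_-=u$ and $u_+=u+\tilde c$. Then
\[\delta(u_\pm\iota_\pm)=(xb^+)\iota_\pm .\]
The right side is supported in a ball about $x$ whose radius is independent of $x$. By (F2) it equals $\delta v_\pm$, where $v_\pm$ is also supported in such a ball. The cocycle $u_\pm\iota_\pm+v_\pm$ is trivial in $H^n_c(F^\pm)=0$. If $x$ is far enough from $W$, then $\deg u_\pm$ is defined and $v_\pm j_\pm=0$. In that case $\deg u_+=\deg u_-=0$, which contradicts $\deg\tilde c=1$.
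\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qi}]
A coarse $PD_n$ group $C$ is of type $FP_\infty$, and $H^i(C;kC)$ is nonzero exactly when $i=n$. So $G$ is of type $FP_{n+1}$, and the Mayer--Vietoris sequence of the graph of groups gives $H^i(G;kG)=0$ for $i\le n$. Thus $G$ and $G'$ satisfy Assumption~\ref{as:main}. Comparing $H^n$ also shows that each edge group has infinite index in the adjacent vertex groups.

Let $C$ stabilize the edge $[v^-,v^+]$ of the Bass--Serre tree. Let $A_0$ be the set of $g\in G$ such that $gv^+$ is closer to $v^+$ than to $v^-$. This is a cut along $C$. It contains $G_{v^+}$ and meets $G_{v^-}$ in $C$, so it is proper. Its preimage $A$ under a quasi-inverse of $f$ is a proper cut along $W=f(C)$, and the sets $Y^\pm=f(G_{v^\pm})$ are as in Proposition~\ref{prop:trapped}.

If $W$ has three disjoint deep cuts, we apply Proposition~\ref{prop:three}. Otherwise, Proposition~\ref{prop:trapped} shows that $H=\Stab(\alpha(A))$ is at finite Hausdorff distance from $W$. So $H$ has infinite index in $G'$, and Section~\ref{sec:two} gives a tree. For $g\in H$ the set $gA$ is a proper cut along $W$, so it is $A$ or $A^*$ up to a shallow set. The vertex $\alpha(A)$ therefore has valence two. Hence $G'$ splits over a subgroup of index at most two in $H$.
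\end{proof}

\section{Cut sets in compact spaces}\label{sec:compact}

Here we prove Theorem~\ref{thm:top} and Corollary~\ref{cor:hyp}. The outline is the same as before, with small supports in place of bounded ones. Throughout, $M$ satisfies Assumption~\ref{as:top}, and $C\subset M$ is a closed, connected, triangulable $d$--manifold which separates $M$.

\subsection{The class of a side}

A \emph{side} of $C$ is a clopen subset $P$ of $M\minus C$ such that both $P$ and $P^*=M\minus(P\cup C)$ are nonempty. The closed sets $A=P\cup C$ and $B=P^*\cup C$ cover $M$. Let
\[\alpha(P)\in H^{d+1}(M)\]
be the image of the generator of $H^d(C)=k$ under the Mayer--Vietoris map. For $\beta\in H^{d+1}(M)$, let $Z(\beta)$ be the set of points $x$ such that $\beta$ restricts to zero on $M\minus U$ for every open $U\ni x$. This set is closed.

We write $k_X$ for the constant sheaf on a closed set $X\subset M$, extended by zero. Fix an injective resolution $k_M\to I^*$, and call the global sections of $I^q$ \emph{cochains}.

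\begin{lemma}\label{lem:small}
For each $\epsilon>0$ there is $\eta>0$ such that every coboundary of degree $q$, $1\le q\le d+1$, which is supported in $N_\eta(x)$ is the coboundary of a cochain supported in $N_\epsilon(x)$.
\end{lemma}

\begin{proof}
By compactness there is $\eta$ such that every $\eta$--ball lies in the smaller set of a pair $U\subset U'$ as in Assumption~\ref{as:top}\eqref{T:punct}, with $\diam U'<\epsilon$. If $\delta u$ is supported in $U$, then $u$ is a cocycle near $M\minus U$. Its reduced class vanishes on $M\minus U'$, and so on an open neighborhood of that set. There $u$ equals a constant or a coboundary $\delta v$. Injective sheaves are flabby, so $v$ extends to $M$. Subtracting the constant or $\delta v$ from $u$ gives a cochain supported in $U'$.
\end{proof}

\begin{proposition}\label{prop:topnonzero}
For every side $P$ of $C$ we have $C\subset Z(\alpha(P))$, $\alpha(P)\ne0$, and $\overline P=P\cup C$.
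\end{proposition}

In particular $(C,\{P,P^*\})$ is a division in the sense of \cite{HM26}.

\begin{proof}
Triangulate $C$. Since $C$ is a manifold, the simplicial boundary maps give an exact sequence of sheaves
\[0\to k_C\to\bigoplus_{\dim\sigma=d}k_\sigma\to\dots\to\bigoplus_{\dim\sigma=0}k_\sigma\to0,\]
where $\sigma$ runs over closed simplices. This is an acyclic resolution, in which any vertex represents the generator of $H^d(C)$. Splice it with $0\to k_M\to k_A\oplus k_B\to k_C\to0$ to get a resolution of $k_M$, and choose a chain map from this resolution to $I^*$ extending the identity.

A sheaf map $k_X\to I^q$ is the same as a cochain supported in $X$. So the chain map consists of $0$--cochains $f_A,f_B$ supported in $A,B$, and cochains $\Theta(\sigma)$ of degree $d+1-\dim\sigma$ supported in $\sigma$, such that
\[f_A+f_B=1,\qquad \delta f_A=\sum_{\dim\sigma=d}\Theta(\sigma),\qquad \delta\Theta(\sigma)=\Theta(\partial\sigma).\]
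For each vertex $v$ the cocycle $\Theta(v)$ represents $\alpha(P)$, so $v\in Z(\alpha(P))$. The triangulation may be arbitrarily fine, and hence $C\subset Z(\alpha(P))$.

Suppose that $\alpha(P)=0$. Choose $\epsilon$ so that neither $P$ nor $P^*$ lies in $N_\epsilon(C)$. As in \eqref{eq:null}, we solve $\delta s(\sigma)=\Theta(\sigma)+s(\partial\sigma)$ by induction on dimension. The right side is a coboundary for vertices because $\alpha(P)=0$, and for other simplices by Assumption~\ref{as:top}\eqref{T:global}. If the triangulation is fine enough, then applying Lemma~\ref{lem:small} at each of the $d+1$ stages keeps every $s(\sigma)$ supported in $N_\epsilon(C)$. Summing over the $d$--simplices, we see that $f_A+\sum s(\sigma)$ is a $0$--cocycle, and so is constant. But it equals $1$ on $P\minus N_\epsilon(C)$ and $0$ on $P^*\minus N_\epsilon(C)$. Thus $\alpha(P)\neq0$.

Finally, the sets $\overline P$ and $B$ also cover $M$. By naturality, the Mayer--Vietoris map defining $\alpha(P)$ factors through $H^d(\overline P\cap C)$. A proper closed subset of $C$ has trivial $H^d$, so $C\subset\overline P$.
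\end{proof}

Point-convergence comes from Wilder's finiteness theorem \cite[Section II.17]{Bre97}. This says that under Assumption~\ref{as:top}\eqref{T:local}, if $K$ and $L$ are compact and $K$ lies in the interior of $L$, then $H^d(L)\to H^d(K)$ has finite rank.

\begin{lemma}\label{lem:nullfamily}
For each $\eta>0$, only finitely many $\beta\in H^{d+1}(M)$ have $\diam Z(\beta)\ge\eta$.
\end{lemma}

\begin{proof}
Cover $M$ by finitely many open sets of diameter less than $\eta/3$. If $\diam Z(\beta)\ge\eta$, then $Z(\beta)$ meets two of them, $U_1$ and $U_2$, with disjoint closures. The class $\beta$ vanishes on $M\minus U_1$ and on $M\minus U_2$. So it lies in the image of the Mayer--Vietoris map from $H^d(M\minus(U_1\cup U_2))$. Choose disjoint open sets $U_i'\supset\overline{U_i}$. The map factors through restriction to $M\minus(U_1'\cup U_2')$, so its image is finite by Wilder's theorem.
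\end{proof}

\subsection{The tree}

Let $G$ act on $M$. The \emph{type} of a translate $C'$ of $C$ is the set of classes of its sides. Let $\V$ be the set of types. This is a transitive $G$--set, so all types have the same cardinality. For $a\in\V$ put
\[Z_a=\bigcap_{\beta\in a}Z(\beta).\]
This closed set contains every translate of type $a$. By Lemma~\ref{lem:nullfamily} each type is finite, and
\begin{equation}\label{eq:types}
\#\{a\in\V\mid\diam Z_a\ge\eta\}<\infty\qquad\text{for every }\eta>0.
\end{equation}

\begin{lemma}\label{lem:topside}
Let $C'$ have type $a$, let $P$ be a side of $C'$, and let $b\neq a$. Then $Z_b$ meets exactly one of $P$ and $P^*$.
\end{lemma}

\begin{proof}
A translate of type $b$ is not equal to $C'$, so it is not contained in $C'$ by invariance of domain. Thus $Z_b$ meets $P\cup P^*$. If it meets both, then every $\beta\in b$ vanishes on $P\cup C'$ and on $P^*\cup C'$. By Mayer--Vietoris, $b=\{\alpha(P)\}\subset a$. As the two types have the same cardinality, $b=a$.
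\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
If $\V$ is finite, then the class of a side has finite orbit. So suppose that $\V$ is infinite. Declare $b\sim_a c$ if $Z_b$ and $Z_c$ meet the same sides of all translates of type $a$. We check the hypotheses of Lemma~\ref{lem:tree}.

(S1). If this fails, there are translates $C_a$ and $C_b$ of types $a$ and $b$, with sides $P$ and $Q$, such that $Z_c$ meets both $P$ and $Q$, while $P\cap Z_b=Q\cap Z_a=\emptyset$. In particular $P\cap C_b=Q\cap C_a=\emptyset$, so
\[\overline{P\cap Q}\subset(P\cup C_a)\cap(Q\cup C_b)=(P\cap Q)\cup(C_a\cap C_b).\]
If $P\cap Q$ were nonempty, it would be a side of $C_a$ whose closure does not contain $C_a$, contrary to Proposition~\ref{prop:topnonzero}. So $P$ is disjoint from $Q\cup C_b$. But $Q\cup C_b$ contains $Z_c$ by Lemma~\ref{lem:topside}, a contradiction.

(S2). Given $b$ and $c$, let $\epsilon>0$ be smaller than the diameters of $Z_b$ and $Z_c$, and choose $\eta$ as in the proof of Lemma~\ref{lem:small}. Suppose $Z_b\subset P\cup C_a$ and $Z_c\subset P^*\cup C_a$, where $P$ is a side of a translate $C_a$ of type $a$. If $\diam C_a<\eta$, then Assumption~\ref{as:top}\eqref{T:punct} in degree zero shows that $\mathbf{1}_P$ is constant outside a set $U'\supset C_a$ of diameter less than $\epsilon$. Then $U'$ contains $Z_b$ or $Z_c$, which is impossible. So $\diam Z_a\ge\eta$, and \eqref{eq:types} leaves finitely many possibilities for $a$.

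(S3). We first show that $Z_a$ has empty interior. Otherwise, since all orbits are dense, the interiors of finitely many sets $Z_{a_1},\dots,Z_{a_m}$ cover $M$. By \eqref{eq:types} there is a type $b\notin\{a_1,\dots,a_m\}$ with $Z_b$ so small that it lies in the interior of some $Z_{a_i}$. Then $Z_{a_i}$ meets every side of a translate of type $b$, contrary to Lemma~\ref{lem:topside}. Now $\bigcup_bZ_b$ is invariant, and hence dense. So for any side $P$ of a translate of type $a$, each of the nonempty open sets $P\minus Z_a$ and $P^*\minus Z_a$ meets some $Z_b$ with $b\neq a$.

Lemma~\ref{lem:tree} now gives the tree. Let $a$ be the type of $C$, and put $Z=Z_a$ and $H=\Stab(a)$. By \eqref{eq:types} the translates of $Z$ form a null family, and only finitely many types $b$ have $Z_b=Z$. Hence $H$ has finite index in $\Stab(Z)$.
\end{proof}

\subsection{Hyperbolic groups}

Bestvina and Mess \cite{BM91} relate the local connectivity of a boundary to the connectivity of complements of points. We use the same dynamical principle.

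\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
Put $M=\partial G$. We verify Assumption~\ref{as:top}\eqref{T:punct} at $x\in U'$. As $x$ is a conical limit point, there are $g_j\in G$ and $p\neq q$ such that $g_jx\to p$ and $g_j\to q$ locally uniformly on $M\minus\{x\}$. Choose closed neighborhoods $K\subset L$ of $q$ as in Assumption~\ref{as:top}\eqref{T:local}, with $p\notin L$. For large $j$ we have $g_j(M\minus U')\subset K$ and $g_jx\notin L$. Then $U=M\minus g_j^{-1}L$ is as required.

Every orbit in $M$ is dense, so Theorem~\ref{thm:top} applies. There are equivariant isomorphisms $\tilde H^i(M)\cong H^{i+1}(G;kG)$ \cite{BM91}, and thus $G$ satisfies Assumption~\ref{as:main} with $n=d+1$. If a nonzero class has finite orbit, then $G$ is a coarse $PD_{d+2}$ group by Theorem~\ref{thm:M2}. Otherwise we have a tree and a closed set $Z\supset C$. A closed subset of $\partial G$ with at least two points whose translates form a null family is the limit set of a quasiconvex subgroup \cite[Proposition 4.3]{HM26}, and that subgroup has finite index in the stabilizer of the set. So the vertex group $H$ is quasiconvex with limit set $Z$.
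\end{proof}

\end{document}
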